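\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{define}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{THM}{Theorem}

\def\F{{\mathbb{F}}}
\def\R{{\mathbb{R}}}
\def\C{{\mathbb{C}}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\cC{{\mathcal C}}
\DeclareMathOperator{\ord}{ord}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{A sharp bound on the number of rich lines in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a set of $n$ points in $\C^d$ has
$O_d\big(n^2/r^{d+1}+\sum_{\ell=2}^{d-1}ns_\ell/r^{\ell+1}+n/r\big)$
lines containing at least $r$ of its points. Here $s_\ell$ is the largest number of points on an $\ell$-dimensional variety whose degree is bounded in terms of $\ell$ alone. Dvir and Gopi conjectured this bound with flats in place of varieties, and noted that varieties of constant degree might be needed. We show that they are needed exactly when $d\ge4$. We also replace $r^d$ by the optimal $r^{d+1}$ in the hyperplane theorem of Dvir and Gopi. This was known only over the reals, or with a loss of $n^\eps$.

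The proof has two parts. The first is a sharp rank bound for the Veronese image of a set with many rich lines, obtained by adding up one orthogonal projection for each line. The second shows that such a set has a piece which polynomials of degree up to a small multiple of $r$ cannot distinguish from a variety of bounded degree.
\end{abstract}

\section{Introduction}

The basic estimate on collinearities in a finite point set is the Szemer\'edi--Trotter theorem. Call a line \emph{$r$-rich} for $V$ if it contains at least $r$ points of $V$, and let $\cL_r(V)$ be the set of these lines. The notation $A\lesssim_d B$ means that $A\le CB$ with $C$ depending only on $d$. Without the subscript, $C$ is absolute.

\begin{thm}[\cite{ST83,Toth,Zahl15}]\label{thm-ST}
Any set $V$ of $n$ points in $\C^2$ satisfies $|\cL_r(V)|\lesssim n^2/r^3+n/r$ for all $r\ge2$.
\end{thm}

In a $d$-dimensional grid with $n$ points and side length much larger than $r$, the number of $r$-rich lines has order $n^2/r^{d+1}$ \cite{SV04}. A union of $n/s$ grids of dimension $\ell$ and size $s$ therefore has about $ns/r^{\ell+1}$ of them. Dvir and Gopi conjectured that these examples are extremal.

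\begin{conjecture}[{\cite[Conjecture A.2]{DG15}}]\label{conj}
Let $V\subset\C^d$ have $n$ points, at most $t_\ell$ of which lie in any $\ell$-flat. Then, for $r\ge2$,
$$|\cL_r(V)|\lesssim_d\frac{n^2}{r^{d+1}}+n\sum_{\ell=2}^{d-1}\frac{t_\ell}{r^{\ell+1}}+\frac nr.$$
\end{conjecture}

They added that flats might have to be replaced by varieties of constant degree, possibly depending on $\ell$. Their main theorem is the bound
$$|\cL_r(V)|\lesssim_d \frac{n^2}{r^{d}}+\frac{nt_{d-1}}{r^2}.$$
It falls short of the conjecture in two ways: the first term is too large by a factor of $r$, and the second does not identify the dimension in which the points concentrate. Our first theorem closes the first gap.

\begin{THM}\label{thm-hyperplane}
Let $d,r\ge2$, and let $V\subset\C^d$ have $n$ points, at most $t$ of which lie in any hyperplane. Then
$$|\cL_r(V)|\le\max\left\{2\cdot8^d\,d!\cdot\frac{n^2}{r^{d+1}},\ \frac{4nt}{r^2}\right\}.$$
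\end{THM}

Our main theorem closes both. Put
$$\Delta_2=1,\qquad\Delta_3=2,\qquad\Delta_\ell=\ell^\ell\quad(\ell\ge4),$$
and call an irreducible variety of dimension $\ell\ge2$ \emph{admissible} if its degree is at most $\Delta_\ell$.

\begin{THM}\label{thm-main}
Let $d,r\ge2$, and let $V\subset\C^d$ have $n$ points, at most $s_\ell$ of which lie on any admissible variety of dimension $\ell$. Then
$$|\cL_r(V)|\lesssim_d\frac{n^2}{r^{d+1}}+n\sum_{\ell=2}^{d-1}\frac{s_\ell}{r^{\ell+1}}+\frac nr.$$
\end{THM}

Each term is attained by a generic union of grids or of lines. Theorem~\ref{thm-main} is the constant degree form of Conjecture~\ref{conj}, and for $d=3$ it is the conjecture itself. We do not claim that $\Delta_\ell$ is optimal for $\ell\ge4$.

\paragraph*{Flats do not suffice}
For $d\ge4$ the conjecture is false as stated, and so is its weaker form \cite[Conjecture 1.3]{DG15}.

\begin{THM}\label{thm-counter}
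For every $d\ge4$ and $A\ge1$ there are $r\ge2$ and a set $V\subset\R^d$ of $n$ points such that
$$|\cL_r(V)|\ge A\left(\frac{n^2}{r^{d+1}}+\frac nr\right),$$
while every complex $\ell$-flat with $1<\ell<d$ contains at most $n/(Ar^{d-\ell})$ points of $V$.
\end{THM}

The example is a variant of one that Solomon and Zhang \cite{SZ17} built on a quadric in $\R^4$ for the analogous question about lines in flats.

\subsection{Related Work}

Hablicsek and Scherr \cite{HS16} obtained the exponent $d+1$ in the hyperplane theorem for subsets of $\R^d$, using polynomial partitioning. Zahl \cite{Zahl16} carried their argument over to $\C^d$ and proved
$$|\cL_r(V)|\lesssim_{d,\eps}\frac{n^{2+\eps}}{r^{d+1}}+\frac{nt_{d-1}}{r^2}.$$
This is incomparable with the bound of Dvir and Gopi, and Theorem~\ref{thm-hyperplane} improves on both.

The case $V\subset\R^3$ of Theorem~\ref{thm-main} follows from the work of Guth and Katz \cite{GK15}. The case $V\subset\R^4$ follows from that of Sharir and Solomon \cite{SS17}, up to a factor $2^{O(\sqrt{\log n})}$. Both deductions are in \cite{DG15}. In $\R^d$, Sharir, Sheffer and Solomon \cite{SSS16} have an incidence bound with a loss of $n^\eps$, in which the degrees of the varieties depend on $\eps$. Walsh \cite{Wal23} has a bound in $\R^d$ with no loss, in which varieties of all degrees must be controlled. To our knowledge, Theorem~\ref{thm-main} and Theorem~\ref{thm-incidence} below are new for every $d\ge4$, even over $\R$.

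Recently Lewko \cite{Lew26} and Miao and Xie \cite{MX26} found algebraic proofs of Theorem~\ref{thm-ST}, which extend to all fields with an extra term in positive characteristic. See also \cite{PSTX26} for rich points of lines in three dimensions. Our method is different from that of \cite{Lew26,MX26} and uses the Hermitian inner product.

\subsection{Overview of the proof}

Suppose that each of $n$ points lies on $k$ lines that are $r$-rich. As in \cite{DG15}, we bound the rank of the Veronese image of the points. Dvir and Gopi use degree $r-2$, which gives one linear relation for each collinear $r$-tuple, and they obtain rank $O(nr/k)$. We use degree about $r/2$ and encode all the relations on a line at once by an orthogonal projection. This gives rank at most $n/k$, and Theorem~\ref{thm-hyperplane} follows. The scheme of rescaling a matrix and then estimating a second moment is the design matrix method of \cite{BDWY,DSW14,DGOS18}. The function we minimize is of the kind used by Barthe \cite{Bar98}; see also \cite{For02}. A related line-by-line estimate, in degree one, is used by Kroeker and Lund \cite{KL26}, who trace it to de Borbon and Panov.

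For Theorem~\ref{thm-main} we need a piece of the configuration that lies on an $\ell$-dimensional variety $W$ of bounded degree and has rank $\gtrsim_d r^\ell$. The rank bound then puts $\gtrsim_d kr^\ell$ points on $W$. We take $W$ of least dimension among the varieties that contain a piece and are cut out transversally by equations of degree much less than $r$. Two facts then have to be proved.

The first is that no further equation of comparable degree holds on the piece. Such an equation might vanish to high order at every point, and we must turn it into a transversal one. We do this with a Frobenius argument modelled on those for symbolic powers and test ideals \cite{HH02,BMS08}.

The second is that $\deg W\le\ell^\ell$. Outside a hypersurface of controlled degree, every line in $W$ moves in a family that covers $W$. This rests on Landsberg's extension \cite{Lan99} of the Cayley--Salmon theorem, of which we include a short proof. High order vanishing propagates along chains of such lines, as in the work of Nadel and Campana on Fano varieties \cite{Nad91,Cam91}, and this bounds the degree.

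The need for transversal equations in problems of this kind was pointed out by Walsh \cite{Wal23}. Tidor, Yu and Zakharov \cite{TYZ26} have developed approximate complete intersections and a Cayley--Salmon theorem for flats. These serve purposes similar to those of Lemmas~\ref{lem-order} and~\ref{lem-open}, though we do not rely on them.

\subsection{Application: Point-line incidences}

The proof also finds many \emph{lines} on $W$. Write $I(V,\cL)$ for the number of incidences between $V$ and $\cL$.

\begin{THM}\label{thm-incidence}
Let $V$ and $\cL$ be finite sets of points and lines in $\C^d$, $d\ge2$. Let $q_\ell$ be the largest number of lines of $\cL$ on an admissible variety of dimension $\ell$, so that $q_d=|\cL|$. Then
$$I(V,\cL)\lesssim_d\sum_{\ell=2}^d|V|^{\frac2{\ell+1}}\,|\cL|^{\frac{\ell-1}{\ell+1}}\,q_\ell^{\frac1{\ell+1}}+|V|+|\cL|.$$
\end{THM}

For $d=3$ this is the Guth--Katz bound over $\C$. For $d=4$ it is the Sharir--Solomon bound over $\C$, without the subpolynomial factor. Walsh's bound for real lines has the same form, with $q_\ell$ replaced by the maximum of $|\{L\in\cL:L\subset W\}|/\deg W$ over all $\ell$-dimensional varieties $W$. It therefore follows from Theorem~\ref{thm-incidence}.

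\subsection{Organization}

Section~\ref{sec-prelim} collects definitions and standard facts. Sections~\ref{sec-hyperplane}, \ref{sec-main}, \ref{sec-counter} and~\ref{sec-incidence} prove the four theorems in order.

\section{Preliminaries}\label{sec-prelim}

Let $\cP_D$ be the space of polynomials on $\C^d$ of degree at most $D$, and let $Z(f_1,\ldots,f_c)$ denote a common zero set. A property holds at a \emph{general} point of an irreducible variety if it holds on a non-empty Zariski open subset.

\subsection{Configurations}

\begin{define}
Let $k,r>0$ be real. A \emph{$(k,r)$-configuration} is a pair $(V,\cL)$ of non-empty finite sets of points and lines, such that each point lies on at least $k$ of the lines and each line contains at least $r$ of the points. It is \emph{connected} if its incidence graph is connected.
\end{define}

Each connected component of a $(k,r)$-configuration is again one. There are two other ways in which we pass to subsets.

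\begin{lem}\label{lem-refine}
\begin{enumerate}
\item[(a)] If $V\ne\emptyset$ and $I(V,\cL)\ge k|V|+r|\cL|$, then $(V,\cL)$ contains a $(k,r)$-configuration.
\item[(b)] Let $(V,\cL)$ be a $(k,r)$-configuration, and let $g$ have degree less than $r$ with $V\not\subset Z(g)$. Then $V\setminus Z(g)$, together with the lines of $\cL$ that meet it, is a $(k,r-\deg g)$-configuration.
\end{enumerate}
\end{lem}
\begin{proof}
For (a), repeatedly delete a point on fewer than $k$ remaining lines, or a line with fewer than $r$ remaining points. Fewer than $k|V|+r|\cL|$ incidences are lost, so some survive. For (b), a line that meets $V\setminus Z(g)$ has at most $\deg g$ points in $Z(g)$.
\end{proof}

\subsection{Hilbert functions}

For $S\subset\C^d$, let $H_S(D)$ be the dimension of the space of restrictions of $\cP_D$ to $S$. This is the rank of the image of $S$ under the Veronese map of degree $D$.

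\begin{lem}\label{lem-hilbert}
There is an integer $E=E(d)\ge1$ such that every irreducible variety $W\subset\C^d$ of dimension $\ell\ge1$ satisfies the following.
\begin{enumerate}
\item[(a)] $H_W(m-1)\ge m^\ell/\ell!$ for all integers $m\ge1$.
\item[(b)] If $H_W(E)\le\binom{\ell E+\ell}{\ell}$, then $\deg W\le\ell^\ell$.
\end{enumerate}
\end{lem}
\begin{proof}
In generic linear coordinates, $x_1,\ldots,x_\ell$ are algebraically independent on $W$, which gives (a). Moreover $\C(W)$ is an extension of $\C(x_1,\ldots,x_\ell)$ of degree $\deg W$, generated by a linear form $\xi$. Suppose that $\deg W>\ell^\ell$. Then the functions $x_1^{\alpha_1}\cdots x_\ell^{\alpha_\ell}\xi^j$ with $0\le j\le\ell^\ell$ are linearly independent on $W$. Hence $H_W(E)\ge(\ell^\ell+1)\binom{E-\ell^\ell+\ell}{\ell}$ for $E\ge\ell^\ell$. The ratio of this bound to $\binom{\ell E+\ell}{\ell}$ tends to $1+\ell^{-\ell}$ as $E\to\infty$, so any large enough $E$ works for all $\ell\le d$.
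\end{proof}

This value of $E$ is fixed from now on.

\subsection{Patches}\label{sec-patches}

Let $f_1,\ldots,f_c\in\cP_D$, where $0\le c\le d$ and $D\ge1$, and let $g$ be a $c\times c$ minor of their Jacobian matrix (with $g=1$ if $c=0$). The set
$$X=Z(f_1,\ldots,f_c)\setminus Z(g),$$
if non-empty, is a complex manifold of dimension $\ell=d-c$. We call it an \emph{$\ell$-dimensional patch of degree $D$}. A \emph{sheet} of $X$ is the Zariski closure $W$ of a connected component of $X$. It is an irreducible variety of dimension $\ell$. The component equals $W\setminus Z(g)$ and consists of smooth points of $W$.

When working with a patch we number the coordinates so that $g$ involves the derivatives in the last $c$ variables. Then $x_1,\ldots,x_\ell$ are local coordinates at each point of $X$. For a polynomial $u$ and $p\in X$, let $\ord_pu$ be the order of vanishing of $u|_X$ at $p$. If $p$ lies on the sheet $W$, this order is finite unless $u$ vanishes on $W$.

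By Cramer's rule there are derivations
$$\delta_i=g\,\partial_i+\sum_{j=1}^cg_{ij}\,\partial_{\ell+j}\qquad(1\le i\le\ell)$$
with coefficients in $\cP_{dD}$ that annihilate $f_1,\ldots,f_c$. In the local coordinates on $X$, $\delta_i$ acts as $g\,\partial/\partial x_i$. Therefore
\begin{equation}\label{eq-order}
\ord_pu\ge j\iff(\delta_{i_1}\cdots\delta_{i_s}u)(p)=0\ \text{ for all }0\le s<j\text{ and all }i_1,\ldots,i_s.
\end{equation}

\subsection{Facts from algebraic geometry}

We use B\'ezout's theorem, quantifier elimination over $\C$, and the fact that an irreducible variety of degree $\Delta$ is the zero set of polynomials of degree at most $\Delta$. We also use generic smoothness: a dominant morphism of irreducible complex varieties is a submersion at a general point of its source. Two further results are needed.

\begin{thm}[{\cite[6.9.1 and 2.4.6]{EGA}}]\label{thm-flat}
Let $\mathcal Z\to T$ be a morphism of finite type to an irreducible variety. There is a non-empty Zariski open set $T^\circ\subset T$ over which it is flat. For every morphism $Y\to T^\circ$, the projection $\mathcal Z\times_TY\to Y$ is then open in the Zariski topology.
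\end{thm}

\begin{thm}[Severi, Segre \cite{Seg48}; see \cite{Rog94}]\label{thm-segre}
Let $W\subset\C^d$ be an irreducible variety of dimension three that contains infinitely many lines through a general point. Then either $\deg W\le2$, or a general point of $W$ lies on a plane contained in $W$.
\end{thm}

\section{Proof of Theorem~\ref{thm-hyperplane}}\label{sec-hyperplane}

All of our counting comes from the following rank bound.

\begin{lem}\label{lem-rank}
Let $(V,\cL)$ be a $(k,r)$-configuration in $\C^d$, and let $m$ be an integer with $1\le m\le r/2$. Then
$$H_V(m-1)\le\frac{|V|}{k}\qquad\text{and}\qquad H_V(m-1)\le\frac{4m|\cL|}{k^2}.$$
\end{lem}
\begin{proof}
Let $k_p$ be the number of lines through $p\in V$, and let $r_L=|L\cap V|$. The restrictions of $\cP_{m-1}$ to $L\cap V$ form the column space of an $r_L\times m$ Vandermonde matrix $B_L$. All its $m\times m$ minors are non-zero. For $w\in\R^V$, let $B_L(w)$ be obtained by multiplying row $p$ of $B_L$ by $e^{w_p/2}$. Let
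$$Q_L=B_L(w)\big(B_L(w)^*B_L(w)\big)^{-1}B_L(w)^*$$
be the orthogonal projection onto its column space, padded with zeros to a $V\times V$ matrix.

\begin{claim}\label{cla-scale}
We can choose $w$ so that $\sum_{L\ni p}(Q_L)_{pp}=\sum_{L\ni p}m/r_L$ for all $p\in V$.
\end{claim}
\begin{proof}
Define
$$\Phi_L(w)=\log\det\big(B_L(w)^*B_L(w)\big)-\frac m{r_L}\sum_{p\in L\cap V}w_p.$$
For $p\in L\cap V$ we have $\partial\Phi_L/\partial w_p=(Q_L)_{pp}-m/r_L$. So it suffices to show that $\Phi=\sum_L\Phi_L$ attains a minimum.

By the Cauchy--Binet formula, the determinant equals $\sum_Sc_S\exp(\sum_{p\in S}w_p)$, where $S$ runs over the $m$-subsets of $L\cap V$ and every $c_S$ is positive. Keep only a set $S$ carrying the $m$ largest values of $w$. Then
$$\Phi_L(w)\ge\log c_S+\frac1{r_L}\sum_{p\in S}\ \sum_{q\in(L\cap V)\setminus S}(w_p-w_q)\ge\log c_S+\frac1{r_L}\Big(\max_{L\cap V}w-\min_{L\cap V}w\Big).$$
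Adding a constant to $w$ on a connected component does not change $\Phi$, so we may fix one coordinate in each component to be zero. The inequality shows that the sublevel sets of $\Phi$ are then compact.
\end{proof}

Fix this $w$, and put $a_p=\sum_{L\ni p}(Q_L)_{pp}$ and $b_p=k_p-a_p$. Since $m/r_L\le1/2$, we have $b_p\ge k_p/2$. Let $N$ be the matrix $\sum_LQ_L$ with its diagonal replaced by zeros. Two distinct points lie on at most one line, and $Q_L=Q_LQ_L^*$. Hence
\begin{equation}\label{eq-row}
\sum_q|N_{pq}|^2=\sum_{L\ni p}\ \sum_{q\ne p}|(Q_L)_{pq}|^2=\sum_{L\ni p}(Q_L)_{pp}\big(1-(Q_L)_{pp}\big)\le\min\{k_p/4,\ a_p\}.
\end{equation}

For $f\in\cP_{m-1}$, define $u\in\C^V$ by $u_p=e^{w_p/2}f(p)$. The vector $Q_Lu$ agrees with $u$ on $L\cap V$ and is zero elsewhere, so $(Nu)_p=b_pu_p$. Thus the Hermitian matrix $M_{pq}=N_{pq}/\sqrt{b_pb_q}$ fixes the vector $(\sqrt{b_p}\,u_p)_p$. These vectors form a space of dimension $H_V(m-1)$. The sum of the squared eigenvalues of $M$ is at least this dimension, and so
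$$H_V(m-1)\le\sum_{p,q}\frac{|N_{pq}|^2}{b_pb_q}\le\sum_{p,q}\frac{|N_{pq}|^2}{b_p^2}\le\sum_p\frac4{k_p^2}\min\{k_p/4,\ a_p\}.$$
The middle step uses $2/(b_pb_q)\le b_p^{-2}+b_q^{-2}$ and $|N_{pq}|=|N_{qp}|$, and the last uses (\ref{eq-row}). Both bounds follow, because $k_p\ge k$ and $\sum_pa_p=m|\cL|$.
\end{proof}

The rest is the minimal degree argument from the joints problem \cite{GK10}, used as in \cite{DG15}.

\begin{proof}[Proof of Theorem~\ref{thm-hyperplane}]
Let $\cL=\cL_r(V)$. For $r<4$ the bound $|\cL|\le n^2/2$ suffices, so assume that $r\ge4$ and $\cL\ne\emptyset$. Put $k=r|\cL|/(2n)$ and $m=\lfloor r/4\rfloor\ge r/8$. Since $I(V,\cL)\ge kn+(r/2)|\cL|$, Lemma~\ref{lem-refine} gives a $(k,r/2)$-configuration $(V',\cL')$ inside $(V,\cL)$.

Suppose that no non-zero member of $\cP_{m-1}$ vanishes on $V'$. Then Lemma~\ref{lem-rank} gives $n/k\ge\binom{m-1+d}{d}\ge(r/8)^d/d!$, which is the first bound of the theorem.

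Otherwise, take such a polynomial $f$ of least degree. By minimality, $\nabla f(p)\ne0$ for some $p\in V'$. As $\deg f<r/2$, all lines of $\cL'$ lie in $Z(f)$, and those through $p$ lie in the tangent hyperplane at $p$. There are at least $k$ of them, and each has at least $r-1\ge r/2$ other points of $V$. So $t\ge kr/2$, which is the second bound.
\end{proof}

\section{Proof of Theorem~\ref{thm-main}}\label{sec-main}

We will deduce the theorem from Lemma~\ref{lem-rank} and the following structural statement.

\begin{prop}\label{prop-structure}
For each $d$ there is $0<\eps\le1/8$ with the following property. Every $(k,r)$-configuration in $\C^d$ with $r\ge1/\eps$ contains a $(k,r/2)$-configuration $(V',\cL')$ for which there is an irreducible variety $W$, of some dimension $\ell\ge1$, such that
\begin{enumerate}
\item the points of $V'$ are smooth points of $W$, and the lines of $\cL'$ lie in $W$;
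\item every polynomial of degree at most $\eps r$ that vanishes on $V'$ vanishes on $W$;
\item $\deg W\le\ell^\ell$.
\end{enumerate}
\end{prop}

In the next two subsections $X$ is a patch of dimension $\ell\ge1$ and degree $D$, with the notation of Section~\ref{sec-patches}.

\subsection{Lowering the order of vanishing}

\begin{lem}\label{lem-order}
Let $V\subset X$ be finite. Suppose that $h\in\cP_D$ vanishes on $V$ and has finite order at some point of $V$. Then some $u\in\cP_{d^2D}$ vanishes on $V$ and has order exactly one at some point of $V$.
\end{lem}
\begin{proof}
Let $\mu=\min_{p\in V}\ord_ph\ge1$, attained at $p_0$. It is enough to find $u\in\cP_{dD}$ that vanishes on $V$ and has $\ord_{p_0}u\le\ell$. Indeed, by (\ref{eq-order}), applying a suitable $\delta_i$ lowers $\min_{p\in V}\ord_pu$ by exactly one. It raises the degree by at most $dD$, and at most $\ell-1$ such steps are needed.

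Suppose that there is no such $u$. At each $p\in V$, the functions $y_i=x_i-p_i$ $(i\le\ell)$ and $z_j=f_j$ $(j\le c)$ are formal coordinates on $\C^d$. For a polynomial $u$, let $u_p(y)$ be its expansion in these coordinates with $z$ set to zero. The order of this power series is $\ord_pu$. By our supposition and linear algebra, there are numbers $\lambda_{\beta,p}$ such that
\begin{equation}\label{eq-dual}
\text{the coefficient of $y^\beta$ in $u_{p_0}$ equals }\sum_{p\in V}\lambda_{\beta,p}\,u(p)\qquad(u\in\cP_{dD},\ |\beta|\le\ell).
\end{equation}

We now pass to a finite field. Let $R\subset\C$ be the ring generated by the coordinates of the points of $V$, the coefficients of $h$ and the $f_j$, the numbers $\lambda_{\beta,p}$ and $1/g(p)$ for $p\in V$, and the inverse of one non-zero coefficient of degree $\mu$ in $h_{p_0}$. Since $g(p)$ is a unit, the coordinate change at each $p$ and its inverse are defined over $R$. The ring $R$ is finitely generated, so its quotient by a maximal ideal is a finite field $\F$. Reduce all the data to $\F$, keeping the same names. (It does not matter if some points become equal.) Each $h_p$ still has order at least $\mu$, with equality at $p_0$. Also (\ref{eq-dual}) holds for all polynomials over $\F$ of degree at most $dD$, since it holds for monomials.

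Let $\rho\ge\mu$ be a power of $|\F|$ and let $a=\lceil\ell\rho/\mu\rceil$. Then $a\le\ell\rho$ and $\ell\rho\le a\mu<(\ell+1)\rho$. The polynomial
$$F=(f_1\cdots f_c)^{\rho-1}h^a$$
has degree at most $d\rho D$. Grouping its monomials by their exponents modulo $\rho$, we can write
$$F=\sum_{\alpha\in\{0,\ldots,\rho-1\}^d}x^\alpha F_\alpha^\rho,\qquad\deg F_\alpha\le dD.$$
In the formal coordinates at any $p\in V$,
\begin{equation}\label{eq-frob}
F\equiv(z_1\cdots z_c)^{\rho-1}h_p(y)^a\pmod{(z_1^\rho,\ldots,z_c^\rho)}.
\end{equation}

Every monomial of $h_p^a$ has degree at least $\ell\rho$, so it is divisible by some $y_i^\rho$. Thus $F$ lies in the ideal $J_p$ of $\F[[x-p]]$ generated by the $\rho$-th powers of the elements of the maximal ideal. Since taking $\rho$-th powers is additive, $J_p$ is generated by the $(x_i-p_i)^\rho$, and the monomials $x^\alpha$ above form a basis modulo $J_p$. Also $F\equiv\sum_\alpha x^\alpha F_\alpha(p)^\rho$ modulo $J_p$. Hence $F_\alpha(p)=0$ for every $\alpha$ and every $p\in V$.

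By (\ref{eq-dual}), each series $(F_\alpha)_{p_0}$ has order at least $\ell+1$. Taking $\rho$-th powers, we see that the expansion of $F$ at $p_0$ lies in the monomial ideal
$$(z_1^\rho,\ldots,z_c^\rho)+(y_1,\ldots,y_\ell)^{(\ell+1)\rho}.$$
But by (\ref{eq-frob}) this expansion contains a monomial $(z_1\cdots z_c)^{\rho-1}y^\beta$ with $|\beta|=a\mu<(\ell+1)\rho$. This is a contradiction.
\end{proof}

\subsection{Chains of lines}

Fix a sheet $W$ of $X$. For $Y\subset W$ put
$$\cC_Y=\{(p,v)\in Y\times\C^d:\ p+\C v\subset W\}.$$
This set is Zariski closed in $Y\times\C^d$. Call a pair $(p,v)$ with $p\in W\cap X$ \emph{movable} if there is a holomorphic map
\begin{equation}\label{eq-psi}
\Psi(y,t)=\gamma(y)+t\,\omega(y),\qquad\gamma(0)=p,\quad\omega(0)=v,
\end{equation}
with values in $W$. Here $t\in\C$, $y$ ranges over a neighborhood of $0\in\C^\ell$, and $\gamma$ is a local parametrization of $X$.

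\begin{lem}\label{lem-open}
There is a multiple $h_1$ of $g$, of degree $\lesssim_dD$ and not identically zero on $W$, such that $U_1=W\setminus Z(h_1)$ has the following properties.
\begin{enumerate}
\item[(a)] For every irreducible locally closed $Y\subset U_1$, every irreducible component of $\cC_Y$ contains $Y\times\{0\}$.
\item[(b)] The movable pairs are dense in $\cC_{U_1}$ in the Euclidean topology.
\end{enumerate}
\end{lem}
\begin{proof}
If $c=0$, take $h_1=1$. Otherwise, let $\mathcal J$ be the affine space of tuples $\phi=(\phi_{ij})$, with $1\le i\le c$ and $1\le j\le\ell+1$, where $\phi_{ij}$ is a form of degree $j$ on $\C^d$. Let $\mathcal Z\subset\mathcal J\times\C^d$ be defined by the equations $\phi_{ij}(v)=0$. By Theorem~\ref{thm-flat} and Noetherian induction, $\mathcal J$ is a finite union of sets $T\setminus Z(G_T)$ over each of which $\mathcal Z$ is flat, where $T$ is an irreducible subvariety and $G_T$ is a polynomial. This decomposition depends only on $d$ and $\ell$.

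Define $\tau:\C^d\to\mathcal J$ by letting $\tau(p)_{ij}(v)$ be the coefficient of $t^j$ in $f_i(p+tv)$. Its coordinates have degree at most $D$. Since $W$ is irreducible, the preimage of one of the sets $T\setminus Z(G_T)$ is Zariski dense in $W$. For this $T$ we have $\tau(W)\subset T$, and we take $h_1=g\cdot(G_T\circ\tau)$.

For irreducible locally closed $Y\subset U_1$, the pullback of $\mathcal Z$ to $Y$ has underlying set
$$\cC'_Y=\{(p,v)\in Y\times\C^d:\ t^{\ell+2}\text{ divides }f_i(p+tv)\text{ for all }i\}\supset\cC_Y.$$
By Theorem~\ref{thm-flat} its projection to $Y$ is open, so every irreducible component $\Gamma$ of $\cC'_Y$ dominates $Y$. The set $\{(p,\lambda v):(p,v)\in\Gamma,\ \lambda\in\C\}$ is irreducible, contains $\Gamma$ and lies in $\cC'_Y$, so it equals $\Gamma$. As $\Gamma$ is closed, it contains $Y\times\{0\}$.

It remains to show that a Euclidean dense subset of $\cC'_{U_1}$ consists of movable pairs. This implies $\cC'_{U_1}=\cC_{U_1}$, and hence both (a) and (b). By generic smoothness, a general point $(p,v)$ of any component of $\cC'_{U_1}$ lies on a local holomorphic section of the projection to $U_1$. Such points are Euclidean dense. The section gives a map $\Psi$ of the form (\ref{eq-psi}) for which each $f_i\circ\Psi$ is divisible by $t^{\ell+2}$. We must check that $\Psi$ takes values in $W$.

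The Jacobian of $\Psi$ has columns $\partial_i\gamma+t\,\partial_i\omega$ $(i\le\ell)$ and $\omega$. So its $(\ell+1)\times(\ell+1)$ minors are polynomials in $t$ of degree at most $\ell$. Now use the coordinates $x_1,\ldots,x_\ell,f_1,\ldots,f_c$ on the target near $p$. In these coordinates every such minor has a row $d(f_i\circ\Psi)$, and so is divisible by $t^{\ell+1}$. By the chain rule and Cauchy--Binet, the original minors are divisible by $t^{\ell+1}$ too, and therefore vanish. Thus $\Psi$ has constant rank $\ell$ near $(0,0)$, and it maps a neighborhood of $(0,0)$ onto an $\ell$-dimensional manifold. This manifold contains the points $\gamma(y)$ for small $y$, so it agrees with $W$ near $p$. By analytic continuation $\Psi$ takes values in $W$.
\end{proof}

\begin{lem}\label{lem-chains}
There is a polynomial $h$, of degree $\lesssim_dD$ and not identically zero on $W$, such that every connected configuration $(V,\cL)$ with points in $W\setminus Z(h)$ and lines in $W$ satisfies
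$$H_V(E)\le\binom{\ell E+\ell}{\ell}.$$
\end{lem}
\begin{proof}
For $p\in X$ let $O_j(p)=\{u\in\cP_E:\ord_pu\ge j\}$. Let $1\le j\le\ell E+1$. By (\ref{eq-order}), $O_j(p)$ is the kernel of a matrix of size $\lesssim_d1$ whose entries are polynomials in $p$ of degree $\lesssim_dD$. Choose a minor of this matrix of largest size among those not identically zero on $W$. Let $h$ be the product of $h_1$ and these $\ell E+1$ minors, and let $U=W\setminus Z(h)$. On $U$ each of the matrices has constant rank, so $O_j(p)$ depends continuously on $p$.

\begin{claim}\label{cla-step}
If $(p,v)\in\cC_U$, $p+v\in U$ and $E<j\le\ell E+1$, then $O_j(p)\subset O_{j-E}(p+v)$.
\end{claim}
\begin{proof}
By continuity and Lemma~\ref{lem-open}(b), we may assume that $(p,v)$ is movable. For $u\in O_j(p)$ write
$$u(\Psi(y,t))=\sum_{i=0}^Et^iu_i(y).$$
The left side vanishes to order at least $j$ at $(0,0)$, so each $u_i$ vanishes to order at least $j-E$ at $0$. For small $t$, the map $y\mapsto\Psi(y,t)$ is a local parametrization of $X$ at $p+tv$, and hence $\ord_{p+tv}u\ge j-E$. The polynomials $\delta_{i_1}\cdots\delta_{i_s}u$ with $s<j-E$ thus vanish at $p+tv$ for all small $t$, and therefore also for $t=1$.
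\end{proof}

Fix $p\in V$. We build irreducible Zariski closed subsets $\{p\}=Y_0\subsetneq Y_1\subsetneq\cdots$ of $U$. Given $Y_i$ and a component $\Gamma$ of $\cC_{Y_i}$, consider the Zariski closure in $U$ of
$$\{q+v:\ (q,v)\in\Gamma,\ q+v\in U\}.$$
It contains $Y_i$ by Lemma~\ref{lem-open}(a). It is irreducible, being the closure of the image of an open subset of $\Gamma$. If it is larger than $Y_i$ for some $\Gamma$, we call it $Y_{i+1}$, and otherwise we stop. The dimension grows at each step, so we stop at some $Y_e$ with $e\le\ell$.

By the stopping rule, if a line $L\subset W$ meets $Y_e$ then $L\cap U\subset Y_e$. Since the configuration is connected, $V\subset Y_e$.

Let $u\in O_{\ell E+1}(p)$. By Claim~\ref{cla-step} and induction on $i$, we have $\ord_qu\ge(\ell-i)E+1$ for all $q\in Y_i$. Here we use that this condition on $q$ is Zariski closed, by (\ref{eq-order}). In particular $u$ vanishes on $V$. So $H_V(E)$ is at most the codimension of $O_{\ell E+1}(p)$ in $\cP_E$. This is at most $\binom{\ell E+\ell}{\ell}$, the number of Taylor coefficients of degree at most $\ell E$ in $\ell$ variables.
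\end{proof}

\subsection{Finding the variety}

\begin{proof}[Proof of Proposition~\ref{prop-structure}]
Let $K=K(d)\ge E$ be an integer such that $\deg h\le KD$ in Lemma~\ref{lem-chains}. Put
$$\Lambda=3d^3K,\qquad\eps=\Lambda^{-d}/4,\qquad D_\ell=\Lambda^{d-\ell}\lceil\eps r\rceil\quad(0\le\ell\le d).$$
Since $\eps r\ge1$, every $D_\ell$ is less than $r/2$.

Let $\ell$ be least such that the given configuration contains a $(k,r-D_\ell)$-configuration $(V_1,\cL_1)$ whose points lie in an $\ell$-dimensional patch $X$ of degree $D_\ell$. The value $\ell=d$ qualifies, with $X=\C^d$. Since $r-D_\ell>D_\ell$, the equations $f_1,\ldots,f_c$ of $X$ vanish on every $L\in\cL_1$. So $L\setminus Z(g)$ is an infinite connected subset of $X$. It follows that $\ell\ge1$ and, after passing to a connected component of $(V_1,\cL_1)$, that all its points and lines lie in one sheet $W$.

\begin{claim}\label{cla-dense}
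Let $(V_2,\cL_2)$ be a $(k,r-(K+1)D_\ell)$-configuration contained in $(V_1,\cL_1)$. Then every polynomial of degree at most $KD_\ell$ that vanishes on $V_2$ vanishes on $W$.
\end{claim}
\begin{proof}
Suppose not. Lemma~\ref{lem-order}, with $D=KD_\ell$, gives a polynomial $u$ of degree at most $d^2KD_\ell$ that vanishes on $V_2$ and has order one at some $p\in V_2$. The gradients of $f_1,\ldots,f_c,u$ are independent at $p$. Let $g'$ be a maximal minor of their Jacobian with $g'(p)\ne0$, so that $\deg g'\le d^3KD_\ell$. Then $V_2\setminus Z(g')$ lies in an $(\ell-1)$-dimensional patch of degree $D_{\ell-1}$. Since $K+1+d^3K\le\Lambda$, Lemma~\ref{lem-refine}(b) shows that it is the point set of a $(k,r-D_{\ell-1})$-configuration. This contradicts the choice of $\ell$.
\end{proof}

Let $h$ be the polynomial of Lemma~\ref{lem-chains} for $X$ and $W$. By Claim~\ref{cla-dense} it does not vanish on all of $V_1$. Remove $Z(h)$ using Lemma~\ref{lem-refine}(b), and let $(V',\cL')$ be a connected component of the result. This is a $(k,r-(K+1)D_\ell)$-configuration, and $(K+1)D_\ell\le D_0<r/2$.

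Item 1 holds by construction. Claim~\ref{cla-dense} applies to $(V',\cL')$ and gives item 2. Since $E\le KD_\ell$, it also gives
$$H_W(E)=H_{V'}(E)\le\binom{\ell E+\ell}{\ell},$$
where the inequality is Lemma~\ref{lem-chains}. Item 3 now follows from Lemma~\ref{lem-hilbert}(b).
\end{proof}

\subsection{Counting on the variety}

We now apply the rank bound on $W$, and lower the degree in dimensions two and three.

\begin{prop}\label{prop-count}
For each $d\ge2$ there is $r_0=r_0(d)$ such that the following holds. For every $(k,r)$-configuration in $\C^d$ with $k\ge1500$ and $r\ge r_0$, some admissible variety, of dimension $2\le\ell\le d$, contains $\gtrsim_dkr^\ell$ of the points and $\gtrsim_dk^2r^{\ell-1}$ of the lines.
\end{prop}
\begin{proof}
Take $(V',\cL')$ and $W$ from Proposition~\ref{prop-structure}. Then $\ell\ge2$, since $W$ contains two lines. Let $m=\lfloor\eps r\rfloor+1\le r/4$. By item 2 and Lemma~\ref{lem-hilbert}(a),
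$$H_{V'}(m-1)=H_W(m-1)\ge(\eps r)^\ell/\ell!.$$
Lemma~\ref{lem-rank} now gives $|V'|\gtrsim_dkr^\ell$ and $|\cL'|\gtrsim_dk^2r^{\ell-1}$. So we are done if $W$ is admissible.

If $\ell=2$, then $\deg W\le4$, and the tangent plane at a point of $V'$ contains at least five lines of $W$. Hence $W$ is this plane. So far we have used only $k\ge5$. In particular, for $d=2$ the proposition holds under this weaker hypothesis.

The remaining case is $\ell=3$ and $3\le\deg W\le27$. Here $W$ is the zero set of polynomials of degree at most $27$. Call a line \emph{stray} if it lies in $W$ but not in any plane contained in $W$.

\begin{claim}\label{cla-stray}
A general point of $W$ lies on at most $729$ stray lines. Every smooth point of $W$ lies on at most $27$ planes contained in $W$.
\end{claim}
\begin{proof}
The lines and planes of $W$ through a smooth point $p$ lie in the tangent $3$-flat. Some defining polynomial of $W$ does not vanish on this flat, which proves the second statement. The directions of the lines form a subset of a projective plane defined by forms of degree at most $27$. If it is finite, it has at most $27^2=729$ elements.

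Suppose it is infinite for general $p$. By Theorem~\ref{thm-segre}, a general $p$ lies on a plane $P\subset W$. Write $W$ near $p$ as a graph over its tangent space. As $W$ is not a flat and $p$ is general, one of the graphing functions has a non-zero quadratic part. This ternary form vanishes on the directions of all lines of $W$ through $p$. In particular it vanishes on the directions of $P$, so it is a product of two linear forms. All these lines therefore lie in $P$ or in one other plane $P'$. If $P'\subset W$, none of them is stray. Otherwise $P'$ contains at most $27$ lines of $W$.
\end{proof}

The property of lying on at most $729$ stray lines is expressed by a first order formula, depending only on $d$, in the point and the coefficients of the equations of $W$. By quantifier elimination it is a Boolean combination of $\lesssim_d1$ polynomial equations of degree $\lesssim_d1$. Let $G$ be the product of those polynomials that do not vanish identically on $W$. The property has constant truth value on $W\setminus Z(G)$, so by Claim~\ref{cla-stray} it holds there.

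For $r_0$ large we have $\deg G\le\eps r$, and so $V'\not\subset Z(G)$ by item 2. Remove $Z(G)$ and then discard the stray lines. What remains is a $(k/2,r/4)$-configuration $(V'',\cL'')$.

For each plane $P\subset W$ that meets $V''$, let $V_P$ and $\cL_P$ be the points and lines of this configuration in $P$. Each line lies in at least one of these planes, and each point or line lies in at most $27$. Hence
$$\sum_PI(V_P,\cL_P)\ge I(V'',\cL'')\ge\frac k4|V''|+\frac r8|\cL''|\ge\sum_P\left(\frac k{108}|V_P|+\frac r{216}|\cL_P|\right).$$
By Lemma~\ref{lem-refine}(a), some plane contains a $(k/108,r/216)$-configuration. Since $k/108\ge5$, the case $d=2$ shows that this plane has the required numbers of points and lines.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Put $k=r|\cL_r(V)|/(2n)$. If $r<2r_0$, then $|\cL_r(V)|\le n^2\lesssim_dn^2/r^{d+1}$. If $k<1500$, then $|\cL_r(V)|\lesssim n/r$. Otherwise, Lemma~\ref{lem-refine}(a) gives a $(k,r/2)$-configuration to which Proposition~\ref{prop-count} applies. With $s_d=n$, we get $s_\ell\gtrsim_dkr^\ell$ for some $2\le\ell\le d$. That is, $|\cL_r(V)|\lesssim_dns_\ell/r^{\ell+1}$.
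\end{proof}

\section{Proof of Theorem~\ref{thm-counter}}\label{sec-counter}

Let $M$ be a large integer, and put $r=8M^7$ and $N=2M^2r$. Let $\sigma(x)=x_1x_3-x_2^2$ and
$$V_0=\{(x,\sigma(x)):\ x\in\{1,\ldots,N\}^3\}\subset\R^4.$$

\begin{claim}\label{cla-quadric}
The set $V_0$ has at least $MN^3/(24r)$ lines that are $r$-rich. A hyperplane of $\C^4$ contains at most $2N^2$ of its points, and a $2$-flat contains at most $2N$.
\end{claim}
\begin{proof}
For $1\le j\le M$, the vector $v_j=(1,j,j^2)$ has $\sigma(v_j)=0$. So $\sigma$ is affine on each line $x+\C v_j$, and this line lifts to a line on the graph of $\sigma$. Take positive integers $x_1,x_2\le N/2$ and $x_3\le j^2$. The resulting lines are distinct, and the points $x+tv_j$ with $t=0,\ldots,r-1$ lie in $\{1,\ldots,N\}^3$. The number of these lines is
$$\frac{N^2}4\sum_{j=1}^Mj^2\ge\frac{N^2M^3}{12}=\frac{MN^3}{24r}.$$

A hyperplane imposes a non-zero equation of degree at most two on $x$. By the Schwartz--Zippel lemma it has at most $2N^2$ solutions in the grid. A $2$-flat has two independent equations, and we may assume that the first does not involve $x_4$. It confines $x$ to a plane, which is a graph over two of the three coordinates. The form $\sigma$ is non-degenerate, so it is not affine on any plane. The second equation is therefore a non-zero equation of degree at most two in those two coordinates, and it has at most $2N$ solutions.
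\end{proof}

Regard $\R^4$ as a subspace of $\R^d$, and let $V$ be a union of $Mr^{d-4}$ generic translates of $V_0$. Then $n=Mr^{d-4}N^3=r^d$, so $n^2/r^{d+1}=n/r$. By Claim~\ref{cla-quadric},
$$|\cL_r(V)|\ge\frac{Mn}{24r}=\frac M{48}\left(\frac{n^2}{r^{d+1}}+\frac nr\right).$$
By genericity, any $d+1$ points from distinct translates are affinely independent. So an $\ell$-flat with $1<\ell<d$ meets at most $d$ translates, and it contains at most $2dN^{\min(\ell,4)-1}$ points of $V$. On the other hand, since $r\le N$,
$$\frac n{r^{d-\ell}}=Mr^{\ell-4}N^3\ge MN^{\min(\ell,4)-1}.$$
Taking $M\ge A\max\{48,2d\}$ proves the theorem. \qed

\section{Proof of Theorem~\ref{thm-incidence}}\label{sec-incidence}

Let $I=I(V,\cL)>0$, and put $k=I/(2|V|)$ and $r=I/(2|\cL|)$. If $k<1500$ or $r<r_0$, then $I\lesssim_d|V|+|\cL|$. Otherwise, Lemma~\ref{lem-refine}(a) and Proposition~\ref{prop-count} give an $\ell$ with $2\le\ell\le d$ and
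$$q_\ell\gtrsim_dk^2r^{\ell-1}\gtrsim_d\frac{I^{\ell+1}}{|V|^2|\cL|^{\ell-1}}.$$
Solving for $I$ gives the $\ell$-th term of the sum. \qed

\begin{thebibliography}{DGOS18}

\bibitem[Bar98]{Bar98} F. Barthe. On a reverse form of the Brascamp--Lieb inequality. \emph{Invent. Math.} 134, 1998.

\bibitem[BDWY13]{BDWY} B. Barak, Z. Dvir, A. Wigderson and A. Yehudayoff. Fractional Sylvester--Gallai theorems. \emph{Proc. Natl. Acad. Sci. USA} 110, 2013.

\bibitem[BMS08]{BMS08} M. Blickle, M. Musta\c{t}\u{a} and K. E. Smith. Discreteness and rationality of $F$-thresholds. \emph{Michigan Math. J.} 57, 2008.

\bibitem[Cam91]{Cam91} F. Campana. Une version g\'eom\'etrique g\'en\'eralis\'ee du th\'eor\`eme du produit de Nadel. \emph{Bull. Soc. Math. France} 119, 1991.

\bibitem[DG15]{DG15} Z. Dvir and S. Gopi. On the number of rich lines in truly high dimensional sets. \emph{31st Symposium on Computational Geometry}, 2015. Statement numbers refer to the arXiv version.

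\bibitem[DGOS18]{DGOS18} Z. Dvir, A. Garg, R. Oliveira and J. Solymosi. Rank bounds for design matrices with block entries and geometric applications. \emph{Discrete Analysis}, 2018.

\bibitem[DSW14]{DSW14} Z. Dvir, S. Saraf and A. Wigderson. Improved rank bounds for design matrices and a new proof of Kelly's theorem. \emph{Forum Math. Sigma} 2, 2014.

\bibitem[For02]{For02} J. Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. System Sci.} 65, 2002.

\bibitem[GK10]{GK10} L. Guth and N. H. Katz. Algebraic methods in discrete analogs of the Kakeya problem. \emph{Adv. Math.} 225, 2010.

\bibitem[GK15]{GK15} L. Guth and N. H. Katz. On the Erd\H{o}s distinct distances problem in the plane. \emph{Ann. of Math.} 181, 2015.

\bibitem[Gro65]{EGA} A. Grothendieck. \'El\'ements de g\'eom\'etrie alg\'ebrique IV, seconde partie. \emph{Publ. Math. IH\'ES} 24, 1965.

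\bibitem[HH02]{HH02} M. Hochster and C. Huneke. Comparison of symbolic and ordinary powers of ideals. \emph{Invent. Math.} 147, 2002.

\bibitem[HS16]{HS16} M. Hablicsek and Z. Scherr. On the number of rich lines in high dimensional real vector spaces. \emph{Discrete Comput. Geom.} 55, 2016.

\bibitem[KL26]{KL26} M. E. Kroeker and B. Lund. Ordinary lines, point degrees, and matroid density. arXiv:2610.21415.

\bibitem[Lan99]{Lan99} J. M. Landsberg. Is a linear space contained in a submanifold? On the number of derivatives needed to tell. \emph{J. Reine Angew. Math.} 508, 1999.

\bibitem[Lew26]{Lew26} M. Lewko. A Szemer\'edi--Trotter theorem in arbitrary fields. arXiv:2609.27023.

\bibitem[MX26]{MX26} C. Miao and R. Xie. The Szemer\'edi--Trotter estimate in finite field with its applications. arXiv:2609.35190.

\bibitem[Nad91]{Nad91} A. M. Nadel. The boundedness of degree of Fano varieties with Picard number one. \emph{J. Amer. Math. Soc.} 4, 1991.

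\bibitem[PSTX26]{PSTX26} T. Pham, C.-Y. Shen, D. T. Tran and B. Xue. Distance conjectures via incidence theorems. arXiv:2610.01795.

\bibitem[Rog94]{Rog94} E. Rogora. Varieties with many lines. \emph{Manuscripta Math.} 82, 1994.

\bibitem[Seg48]{Seg48} B. Segre. Sulle $V_n$ contenenti pi\`u di $\infty^{n-k}$ $S_k$, I and II. \emph{Atti Accad. Naz. Lincei Rend.} 5, 1948.

\bibitem[SS17]{SS17} M. Sharir and N. Solomon. Incidences between points and lines in $\R^4$. \emph{Discrete Comput. Geom.} 57, 2017.

\bibitem[SSS16]{SSS16} M. Sharir, A. Sheffer and N. Solomon. Incidences with curves in $\R^d$. \emph{Electron. J. Combin.} 23, 2016.

\bibitem[ST83]{ST83} E. Szemer\'edi and W. T. Trotter. Extremal problems in discrete geometry. \emph{Combinatorica} 3, 1983.

\bibitem[SV04]{SV04} J. Solymosi and V. Vu. Distinct distances in high dimensional homogeneous sets. \emph{Contemp. Math.} 342, 2004.

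\bibitem[SZ17]{SZ17} N. Solomon and R. Zhang. Highly incidental patterns on a quadratic hypersurface in $\R^4$. \emph{Discrete Math.} 340, 2017.

\bibitem[T\'ot15]{Toth} C. D. T\'oth. The Szemer\'edi--Trotter theorem in the complex plane. \emph{Combinatorica} 35, 2015.

\bibitem[TYZ26]{TYZ26} J. Tidor, H.-H. H. Yu and D. Zakharov. The Erd\H{o}s distinct distances problem in $\R^3$. arXiv:2608.14454.

\bibitem[Wal23]{Wal23} M. N. Walsh. Concentration estimates for algebraic intersections. \emph{Amer. J. Math.} 145, 2023.

\bibitem[Zah15]{Zahl15} J. Zahl. A Szemer\'edi--Trotter type theorem in $\R^4$. \emph{Discrete Comput. Geom.} 54, 2015.

\bibitem[Zah16]{Zahl16} J. Zahl. A note on rich lines in truly high dimensional sets. \emph{Forum Math. Sigma} 4, 2016.

\end{thebibliography}

\end{document}
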